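\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lem]{Example}
\newtheorem{remark}[lem]{Remark}
\newtheorem{defn}[lem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}

\title[A strong Killip-Simon theorem]{Bernstein-Szeg\H{o} measures, sum rules, and a strong Killip-Simon theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the orthogonality measures of the Jacobi matrices whose entries satisfy $\sum n((a_n-1)^2+b_n^2)<\infty$. The result stands to the Killip-Simon theorem as the strong Szeg\H{o} theorem stands to Szeg\H{o}'s theorem. The measure must be absolutely continuous on $(-2,2)$, and three explicit series must converge. They involve, respectively, the Chebyshev coefficients of the logarithm of the density, the logarithms of the masses outside $[-2,2]$, and the mutual Green energy of the mass points, of which there may be infinitely many. The proof rests on an extremal property of Bernstein-Szeg\H{o} measures and on a step-by-step inequality for Bernstein-Szeg\H{o} weights.
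\end{abstract}

\maketitle

\section{Introduction}\label{se1}
A central problem in the theory of orthogonal polynomials is to find conditions on a measure which are both necessary and sufficient for a given decay of its recurrence coefficients. On the unit circle there are three classical results of this kind \cite{simon}. Szeg\H{o}'s theorem describes the measures with $\sum|\alpha_n|^2<\infty$, and Baxter's theorem \cite{ba} those with $\sum|\alpha_n|<\infty$. The strong Szeg\H{o} theorem, in the form due to Ibragimov and Golinskii \cite{ib,gib}, says that $\sum n|\alpha_n|^2<\infty$ exactly when the measure is $e^{f}d\theta$ with $\sum_{k\ge1} k|\hat f(k)|^2<\infty$. On the real line, with $a_n\to1$ and $b_n\to0$, the problem is harder because of the end points $\pm2$ and the mass points outside $[-2,2]$. Coefficients with $\sum n(|a_n-1|+|b_n|)<\infty$ were treated by Guseinov \cite{gus} and by Geronimo and Nevai \cite{gn}. Exponential decay was characterized by Geronimo \cite{ger}, Damanik and Simon \cite{ds}, and Geronimo and Iliev \cite{gi}. In the last paper Bernstein-Szeg\H{o} measures are used to separate the masses from the absolutely continuous part. Ryckman \cite{ry1,ry2} proved a strong Szeg\H{o} theorem for the class in which the \emph{tails} $\sum_{k>n}b_k$ and $\sum_{k>n}(a_k^2-1)$ are square summable with the weight $n$; see also \cite{gky}. In all of these classes the decay is so fast that there are only finitely many mass points. The theorem of Killip and Simon \cite{ks}, which is the analog of Szeg\H{o}'s theorem, describes the measures with $\sum((a_n-1)^2+b_n^2)<\infty$. It allows infinitely many mass points, but it gives no rate of decay. The corresponding analog of the strong Szeg\H{o} theorem concerns the condition
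\begin{equation}\label{main}
\sum_{n=1}^\infty n\left((a_n-1)^2+b_n^2\right)<\infty .
\end{equation}
This condition is implied by each of those in \cite{gus,gn,ger,ds,gi,ry1,ry2}, and to our knowledge its spectral meaning has not been determined.

In this paper we describe all measures for which \eqref{main} holds. Let $\sigma$ be the density of the measure, let $c_k$ be the coefficients of $\log\sigma$ in the Chebyshev polynomials of the second kind, and let $\rho_j$ be the masses at the points $z_j+1/z_j$, $|z_j|<1$, outside $[-2,2]$. Our main result, Theorem~\ref{thmain}, says that \eqref{main} holds if and only if the measure is absolutely continuous on $(-2,2)$, its essential support is $[-2,2]$, and the series
$$
\sum_k kc_k^2,\qquad \sum_j(1-|z_j|)^2\log\frac1{\rho_j},\qquad
\sum_{i\ne j}(1-|z_i|)(1-|z_j|)\log\left|\frac{1-z_iz_j}{z_i-z_j}\right|
$$
converge. Thus the density, the masses and the positions of the mass points obey separate conditions. The Killip-Simon theorem restricts neither the size of the masses nor the distance between mass points, whereas here both enter. In Section~\ref{se2} we bound the tail of the Killip-Simon sum by a functional which can be evaluated on any nonnegative polynomial, and we show that the Bernstein-Szeg\H{o} approximations make this functional small. In Section~\ref{se3} we prove an inequality for Bernstein-Szeg\H{o} weights which takes the place of the strong Szeg\H{o} identity, and we deduce the condition on the density. Section~\ref{se4} relates the last two series to the positions of the eigenvectors. In Section~\ref{se5} we construct the polynomials needed for the converse, by applying the strong Szeg\H{o} theorem on each dyadic scale near $\pm2$ and joining the pieces by convexity. We then obtain the main theorem, and as a consequence a description of the possible sets of eigenvalues.

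\section{Bernstein-Szeg\H{o} approximations}\label{se2}
Let $\rho$ be a probability measure on $\R$ with compact infinite support. Its orthonormal polynomials satisfy
\begin{equation}\label{rec}
a_{n+1}p_{n+1}(x)+b_np_n(x)+a_np_{n-1}(x)=xp_n(x),\qquad p_{-1}=0,\quad p_0=1,
\end{equation}
with $a_n>0$ and $b_n$ real. We denote by $J$ the Jacobi matrix of \eqref{rec}, acting on $\ell^2(\{0,1,\dots\})$, and by $T_k$ and $U_k$ the Chebyshev polynomials. The case $a_n=1$, $b_n=0$ corresponds to the measure
$$
d\mu=\frac1{2\pi}\sqrt{4-x^2}\,dx=\frac2\pi\sin^2\theta\,d\theta,\qquad x=2\cos\theta,\quad 0<\theta<\pi,
$$
whose orthonormal polynomials are $U_k(x/2)$. For $f\in L^1(\mu)$ and $k\ge1$ we set
$$
c_k(f)=\int f(x)U_{k-1}(x/2)\,d\mu=\frac2\pi\int_0^\pi f(2\cos\theta)\sin\theta\sin k\theta\,d\theta .
$$
All Jacobi matrices below have essential spectrum $[-2,2]$, which under \eqref{main} is a consequence of Weyl's theorem. We write
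$$
d\rho=\sigma\,dx+d\rho_s=v\,d\mu+d\rho_s,
$$
where $\rho_s$ is singular. Outside $[-2,2]$ the measure consists of masses $\rho_j>0$ at distinct points
$$
x_j=z_j+1/z_j,\qquad z_j=\pm e^{-\kappa_j},\quad \kappa_j>0,
$$
and $\kappa_j\to0$ if there are infinitely many of them.

\begin{defn}\label{class}
We denote by $\cN$ the class of measures $\rho$ which satisfy the following conditions:
\begin{itemize}
\item[(a)] the essential support of $\rho$ is $[-2,2]$, and $\rho_s((-2,2))=0$;
\item[(b)] $\log\sigma\in L^1(\mu)$ and $\displaystyle\sum_{k\ge1} k\,c_k(\log\sigma)^2<\infty$;
\item[(c)] $\displaystyle\sum_j(1-|z_j|)^2\log\frac1{\rho_j}<\infty$;
\item[(d)] $\displaystyle\sum_{i\ne j}(1-|z_i|)(1-|z_j|)\,g_{ij}<\infty$, where $\displaystyle g_{ij}=\log\left|\frac{1-z_iz_j}{z_i-z_j}\right|$.
\end{itemize}
\end{defn}

\begin{remark}
Masses at $\pm2$ are allowed. Since $c_k(\log\sin\theta)=O(k^{-2})$, we may replace $\sigma$ by $v$ in (b). The number $g_{ij}>0$ is the Green function of the complement of $[-2,2]$ evaluated at $(x_i,x_j)$.
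\end{remark}

Set
$$
e_n=\tfrac12b_{n-1}^2+a_n^2-1-\log a_n^2,\qquad \cE_n=\sum_{k>n}e_k,\qquad \cW=\sum_{n\ge1}ne_n=\sum_{n\ge0}\cE_n .
$$
Then $e_n\ge0$, and \eqref{main} is equivalent to $\cW<\infty$. Let $F(x)=0$ for $|x|\le2$ and $F(x)=\int_2^{|x|}\sqrt{t^2-4}\,dt$ for $|x|>2$, so that
$$
F(x_j)=\sinh2\kappa_j-2\kappa_j,\qquad |F'(x_j)|=2\sinh\kappa_j .
$$
The sum rule of Killip and Simon \cite{ks} (see also \cite[Chapter 3]{simon2}) states that for every Jacobi matrix with essential spectrum $[-2,2]$,
\begin{equation}\label{KS}
\cE_0=-\int\log v\,d\mu+\tr F(J),\qquad \tr F(J)=\sum_jF(x_j).
\end{equation}
Both terms on the right are nonnegative, and the two sides are finite or infinite together. In the rest of this section we assume that $\cE_0<\infty$.

We use three matrices derived from $J$. The $n\times n$ upper left corner is denoted by $J_{[n]}$. The matrix obtained by deleting the first $n$ rows and columns is denoted by $J^{(n)}$. Applying \eqref{KS} to it gives
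\begin{equation}\label{strip}
\tr F(J^{(n)})\le\cE_n .
\end{equation}
Finally, $J_n$ is the matrix obtained by setting $a_{k+1}=1$ and $b_k=0$ for $k\ge n$. Its measure $\rho^n$ is of Bernstein-Szeg\H{o} type. It has the same moments as $\rho$ up to order $2n$, and by \cite[Theorem 2.1]{gi} its restriction to $[-2,2]$ is $d\mu/P_n$, where
$$
P_n(x)=p_n(x)^2-a_nx\,p_n(x)p_{n-1}(x)+a_n^2p_{n-1}(x)^2 .
$$
Subtracting the sum rules for $J$ and $J_n$ we find
\begin{equation}\label{tail}
\cE_n=-\int\log(P_nv)\,d\mu+\tr F(J)-\tr F(J_n).
\end{equation}
The matrices $J$ and $J_n$ have the same corner $J_{[n]}$. By the min-max principle, $\tr F(J_{[n]})$ is therefore at most $\tr F(J)$ and at most $\tr F(J_n)$, and the quantity
$$
\Delta_n=\Delta_n(J)=\tr F(J)-\tr F(J_{[n]})
$$
is nonnegative and nonincreasing in $n$.

Let $\Psi(t)=t-1-\log t$. This function is convex and nonnegative, and
\begin{equation}\label{psi}
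\Psi(t+s)\le\Psi(t)+s\quad(s\ge0),\qquad \Psi(st)\le\Psi(t)-\log s\quad(0<s\le1).
\end{equation}
For a nonnegative polynomial $P\not\equiv0$ we define
$$
\cD(P)=\int\Psi(Pv)\,d\mu+\int P\,d\rho_s=\int P\,d\rho-1-\int\log(Pv)\,d\mu .
$$
Our first lemma is a form of the well known maximum entropy property of Bernstein-Szeg\H{o} measures, adapted to the presence of masses.

\begin{lem}\label{var}
If $P\ge0$ on $\R$ and $\deg P\le2n$, then $\cE_n\le\cD(P)+\Delta_n$.
\end{lem}
\begin{proof}
Since $\log t\le t-1$ and $P\ge0$ on the support of $\rho^n$,
$$
\int\log\frac P{P_n}\,d\mu\le\int\frac P{P_n}\,d\mu-1\le\int P\,d\rho^n-1=\int P\,d\rho-1 .
$$
Substitute this into \eqref{tail} and use $\tr F(J_n)\ge\tr F(J_{[n]})$.
\end{proof}

The normalized eigenvector of $J$ at $x_j$ is $\phi_j(m)=\sqrt{\rho_j}\,p_m(x_j)$. Bessel's inequality gives $\sum_j\phi_j(m)^2\le1$ for every $m$. Set
$$
\pi_j(n)=\sum_{m\ge n}\phi_j(m)^2,\qquad X_j=\sum_{m\ge0}(m+1)\phi_j(m)^2,\qquad \cT_n=\sum_jF(x_j)\pi_j(n).
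$$
Thus $X_j=\sum_{n\ge0}\pi_j(n)$ is the mean position of $\phi_j$, and $\sum_{n\ge0}\cT_n=\sum_jF(x_j)X_j$. The next lemma uses the IMS localization formula \cite{cfks}.

\begin{lem}\label{ims}
For $n\ge1$ we have
\begin{equation}\label{ims1}
\cT_{2n}\le\cE_n+Cn^{-4/3},\qquad \Delta_{2n}\le\cT_n+Cn^{-4/3},
\end{equation}
where $C$ depends only on an upper bound for $\cE_0$. Consequently
\begin{equation}\label{ims2}
\sum_j\kappa_j^3X_j\le C(1+\cW),\qquad \sum_{n\ge1}\Delta_n\le C\Big(1+\sum_j\kappa_j^3X_j\Big).
\end{equation}
\end{lem}
\begin{proof}
Let $0\le\eta_m\le1$ be a sequence which is constant for $m\le n$ and for $m\ge2n$, and linear in between. From $J\phi_j=x_j\phi_j$ we obtain
$$
\langle\eta\phi_j,(J-x_j)\eta\phi_j\rangle=-\sum_ma_{m+1}(\eta_{m+1}-\eta_m)^2\phi_j(m)\phi_j(m+1).
$$
The modulus of the right-hand side is at most $Cn^{-2}t_j$, where $t_j=\sum_{m=n}^{2n}\phi_j(m)^2$. Let $J'$ be the restriction of $J$ to a set of indices containing the support of $\eta$. For $t>2$ the operator $\sum_{x_j>t}\langle\eta\phi_j,\cdot\rangle\eta\phi_j$ lies between $0$ and $1$. Hence
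$$
\sum_j(x_j-t)_+\|\eta\phi_j\|^2\le\tr(J'-t)_++Cn^{-2}\sum_{x_j>t}t_j .
$$
Integrate this against $F''(t)\,dt$ over $(2,\infty)$, and do the same to the left of $-2$. The result is
$$
\sum_jF(x_j)\|\eta\phi_j\|^2\le\tr F(J')+Cn^{-2}\sum_j\kappa_jt_j .
$$
We have $t_j\le1$ and $\sum_jt_j\le n+1$, while $\sum\kappa_j^3\le C$ by \eqref{KS}. H\"older's inequality gives $\sum\kappa_jt_j\le Cn^{2/3}$.

If $\eta$ rises from $0$ to $1$ we take $J'=J^{(n)}$. Then $\|\eta\phi_j\|^2\ge\pi_j(2n)$, and \eqref{strip} gives the first inequality in \eqref{ims1}. If $\eta$ falls from $1$ to $0$ we take $J'=J_{[2n]}$. Then $\|\eta\phi_j\|^2\ge1-\pi_j(n)$, which gives the second. Since $\cT_n$ and $\Delta_n$ are nonincreasing and $F(x_j)$ is comparable to $\kappa_j^3$, summing over $n$ yields \eqref{ims2}.
\end{proof}

The polynomial $P_n$ may be negative outside $[-2,2]$, so it cannot be used in Lemma~\ref{var}. This is repaired by setting
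$$
\tilde P_n=P_n+n^{-2}\,T_n(x/2)^2\,(p_n^2+a_n^2p_{n-1}^2).
$$
Indeed,
\begin{equation}\label{lowP}
P_n\ge(1-|x|/2)(p_n^2+a_n^2p_{n-1}^2),
\end{equation}
and $|T_n(x/2)|\ge1+n^2(|x|/2-1)$ for $|x|\ge2$. Thus $\tilde P_n\ge0$ on $\R$, and $\deg\tilde P_n\le4n$.

\begin{lem}\label{bsconv}
If $\cW<\infty$ then
$$
\sum_{n\ge1}\int\Psi(P_nv)\,d\mu\le C,\qquad \sum_{n\ge1}\int\Psi(\tilde P_nv)\,d\mu\le C,
$$
where $C$ depends only on an upper bound for $\cW$.
\end{lem}
\begin{proof}
By \eqref{psi}, the $n$th term of the second series exceeds that of the first by at most $n^{-2}(1+a_n^2)$. So it is enough to consider the first series.

From \eqref{rec} we have $\int P_n\,d\rho=1$. Together with \eqref{lowP} this gives
$$
\int P_nv\,d\mu-1\le-\sum_j\rho_jP_n(x_j)\le C\sum_j\kappa_j^2\left(\phi_j(n)^2+\phi_j(n-1)^2\right).
$$
The sum over $n$ of the right-hand side is at most $C\sum\kappa_j^2$. The inequality $\kappa^2\le\kappa^3(m+1)+(m+1)^{-2}$ and \eqref{ims2} show that
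$$
\sum_j\kappa_j^2=\sum_{j,m}\kappa_j^2\phi_j(m)^2\le\sum_j\kappa_j^3X_j+2\le C .
$$
Next, \eqref{tail} and $\tr F(J)\ge\tr F(J_{[n]})$ give
$$
-\int\log(P_nv)\,d\mu\le\cE_n+\Delta_n(J_n).
$$
For $n<4$ we have $\Delta_n(J_n)\le\cE_0$. For $n\ge4$ let $m=\lfloor n/4\rfloor$ and apply both inequalities in \eqref{ims1} to the matrix $J_n$. Its tails do not exceed those of $J$, so $\Delta_n(J_n)\le\cE_m+Cm^{-4/3}$. These bounds are summable in $n$.
\end{proof}

\section{Chebyshev coefficients}\label{se3}
For a real integrable function $f$ on the unit circle set
\begin{equation}\label{douglas}
\|f\|^2=\sum_{k\ge1}k|\hat f(k)|^2=\frac1{8\pi^2}\iint\frac{|f(\theta)-f(\theta')|^2}{|e^{i\theta}-e^{i\theta'}|^2}\,d\theta\,d\theta' .
\end{equation}
If $\|f\|<\infty$, the strong Szeg\H{o} theorem \cite{ib}, \cite[Chapter 6]{simon} says that $e^f$ is integrable and that its $n\times n$ Toeplitz determinants $D_n$ satisfy $\log D_n-n\hat f(0)\to\|f\|^2$. Let $\varphi_n$ be the orthonormal polynomials for $e^fd\theta/2\pi$. Then
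$$
\int|\varphi_n|^2e^f\,\frac{d\theta}{2\pi}=1,\qquad \int\log|\varphi_n|^2\,\frac{d\theta}{2\pi}=\log\frac{D_n}{D_{n+1}},
$$
with $D_0=1$, so the theorem can be written as
\begin{equation}\label{SS}
\sum_{n\ge0}\int\Psi(|\varphi_n|^2e^f)\,\frac{d\theta}{2\pi}=\|f\|^2 .
\end{equation}
The term $n=0$ gives the Lebedev-Milin inequality
\begin{equation}\label{LM}
\int e^f\,\frac{d\theta}{2\pi}\le\exp\big(\hat f(0)+\|f\|^2\big).
\end{equation}

On the real line we have the following substitute for one half of \eqref{SS}. As in the step-by-step sum rules of \cite{ks}, we remove one row and column at a time.

\begin{thm}\label{step}
Let $P$ be a polynomial which is positive on $[-2,2]$, and suppose that $d\rho=d\mu/P$ is a probability measure. Then
\begin{equation}\label{stepineq}
\sum_{k\ge1}k\,c_k(\log P)^2\le4\sum_{n\ge0}\Big(2\cE_n+(\log a_{n+1}-\cE_{n+1})\log a_{n+1}\Big)\le C\,\cW,
\end{equation}
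where $C$ depends only on an upper bound for $\cE_0$.
\end{thm}
\begin{proof}
Let $\rho^{(n)}$ be the measure of $J^{(n)}$, and for $x=z+1/z$, $|z|<1$, set $M_n(z)=\int(x-t)^{-1}d\rho^{(n)}(t)$. These functions satisfy
\begin{equation}\label{ricc}
1/M_n=x-b_n-a_{n+1}^2M_{n+1}.
\end{equation}
Suppose that $d\rho^{(n)}=v_n\,d\mu$ with $v_n$ positive and analytic on $[-2,2]$, as is the case for $n=0$. Then $M_n(z)=\sum_kc_k(v_n)z^k$ is analytic on the closed disk, and $\Im M_n(e^{i\theta})=v_n\sin\theta$. It follows that $M_n(z)/z$ has no zeros on the closed disk. By \eqref{ricc}, $M_{n+1}$ is also analytic there, and $d\rho^{(n+1)}=v_{n+1}\,d\mu$ with
$$
v_{n+1}=v_n/|a_{n+1}M_n(e^{i\theta})|^2 .
$$
So the supposition holds for every $n$. Set $y_n=\log v_n$ and $A_n=\sum_kk\,c_k(y_n)^2$. By \eqref{KS} we have $c_1(y_n)=-\cE_n$. Since $\rho$ is a Bernstein-Szeg\H{o} weight, $y_n=0$ for large $n$ \cite[Theorem 2.1]{gi}. It is therefore enough to estimate $A_n-A_{n+1}$.

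Fix $n$, put $a=a_{n+1}$, and write
$$
\log\frac{aM_n(z)}z=\sum_{k\ge0}h_kz^k=h(\theta)+i\beta(\theta),\qquad z=e^{i\theta}.
$$
The $h_k$ are real, $h_0=\log a$, and $2h=y_n-y_{n+1}$. For $0<\theta<\pi$ the argument of $M_n$ is $\theta+\beta\in(0,\pi)$. Hence
$$
s(\theta):=\log\frac{\sin(\theta+\beta)}{\sin\theta}=y_n-h+\log a=\frac{y_n+y_{n+1}}2+\log a .
$$
We have $c_1(h)=h_0-h_2/2$ and $c_k(h)=(h_{k-1}-h_{k+1})/2$ for $k\ge2$. Comparing Fourier series, we find
$$
\sum_{k\ge1}k\,c_k(h)\sin k\theta=(\beta\sin\theta)'+\log a\,\sin\theta .
$$
Since $c_1(s)-c_1(h)=\log a-\cE_{n+1}$, it follows that
\begin{equation}\label{diff}
\frac{A_n-A_{n+1}}4=\sum_kk\,c_k(s-\log a)\,c_k(h)=I+(\log a-\cE_{n+1})\log a,
\end{equation}
where
$$
I=\frac2\pi\int_0^\pi s\,\sin\theta\,(\beta\sin\theta)'\,d\theta .
$$

We claim that $I\le2\cE_n$. Define
$$
D=\beta\cot\theta-s,\qquad \Lambda=\int_\theta^{\theta+\beta}\log\frac{\sin t}{\sin\theta}\,dt .
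$$
The concavity of $\log\sin t$ shows that $D\ge0$. Moreover
\begin{equation}\label{intD}
\frac2\pi\int_0^\pi D\sin^2\theta\,d\theta=\frac{h_2}2-c_1(s)=\log a-c_1(h+s)=-c_1(y_n)=\cE_n .
\end{equation}
Differentiating $\Lambda$ gives $s\beta'=\Lambda'+D$, and an integration by parts yields
$$
I=\frac2\pi\int_0^\pi\left[D\sin^2\theta+(s\beta-2\Lambda)\sin\theta\cos\theta\right]d\theta .
$$
The integrand in $\Lambda$ is concave, so it lies between its chord and its tangent at $t=\theta$:
$$
us\le\log\frac{\sin(\theta+u\beta)}{\sin\theta}\le u\beta\cot\theta,\qquad 0\le u\le1 .
$$
Integrating in $u$ we see that $s\beta-2\Lambda=-\vartheta\beta D$ for some $\vartheta=\vartheta(\theta)\in[0,1]$. Thus
$$
I=\frac2\pi\int_0^\pi(1-\vartheta\beta\cot\theta)\,D\sin^2\theta\,d\theta .
$$
If $\theta\le\pi/2$ then $-\beta\cot\theta\le\theta\cot\theta\le1$. If $\theta\ge\pi/2$ the same bound follows from $\beta<\pi-\theta$. The claim now follows from \eqref{intD}.

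Summing \eqref{diff} over $n$ gives the first inequality in \eqref{stepineq}. The second holds because $|\log a_n|\le C$ and $(\log a_n)^2\le Ce_n$.
\end{proof}

Lemmas~\ref{var} and \ref{bsconv} allow us to discard the masses and reduce the general case to Theorem~\ref{step}.

\begin{thm}\label{necac}
If \eqref{main} holds, then $\rho$ satisfies conditions {\rm(a)} and {\rm(b)} of Definition~\ref{class}.
\end{thm}
\begin{proof}
Below, $C$ depends only on $\cW$. Fix $N$. By \eqref{KS} for $J_N$ we have $0\le c_1(\log P_N)\le\cW$. For small $\epsilon>0$ consider the probability measure
$$
d\nu=\frac{\gamma\,d\mu}{P_N+\epsilon}.
$$
Here $\gamma\ge1$, because $\int d\mu/P_N\le1$. Hence $\cE_0(\nu)\le\int\log(P_N+\epsilon)\,d\mu\le\cW+1$.

Let $\tilde P_n$ be the polynomials of Lemma~\ref{bsconv} for the matrix $J_N$. Apply Lemma~\ref{var} to $\nu$, which has no mass points, with the polynomial $(\tilde P_n+\epsilon)/\gamma$. We obtain
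$$
\cE_{2n}(\nu)\le\int\Psi\bigg(\frac{\tilde P_n+\epsilon}{P_N+\epsilon}\bigg)d\mu\le\int\Psi\bigg(\frac{\tilde P_n}{P_N}\bigg)d\mu,
$$
since the first quotient lies between the second and $1$. By Lemma~\ref{bsconv}, $\cW(\nu)\le C$. The factor $\gamma$ affects only $c_1$, so Theorem~\ref{step} gives $\sum_{k\ge2}k\,c_k(\log(P_N+\epsilon))^2\le C$. Letting $\epsilon\to0$ we find
\begin{equation}\label{unif}
\sum_{k\ge1}k\,c_k(\log P_N)^2\le C\qquad\text{for all }N .
\end{equation}

We have $|\log t|\le C(\Psi(t)+\sqrt{\Psi(t)})$. Lemma~\ref{bsconv} for $J$ therefore shows that $\log P_N\to-\log v$ in $L^1(\mu)$, and (b) follows from \eqref{unif} by Fatou's lemma.

Finally, \eqref{unif} says that the odd functions $\sin\theta\log P_N(2\cos\theta)$ are bounded in the norm \eqref{douglas}. Applying \eqref{LM} to their multiples, we see that $1/P_N$ is bounded in $L^2$ on each compact subinterval of $(-2,2)$. Since $\rho^N\to\rho$ weakly, $\rho$ is absolutely continuous on $(-2,2)$. This is the argument used on the circle in \cite{gib}.
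\end{proof}

\section{Mass points}\label{se4}
From now on the constants $C$ and $c$ may depend on $\rho$. The $\kappa_j$ are bounded, so $1-|z_j|$ may be replaced by $\kappa_j$ in (c) and (d). If $x_i$ and $x_j$ have the same sign, then
$$
e^{-g_{ij}}=\frac{\sinh(|\kappa_i-\kappa_j|/2)}{\sinh((\kappa_i+\kappa_j)/2)},
$$
and therefore
\begin{equation}\label{green}
c\,\frac{|\kappa_i-\kappa_j|}{\kappa_i+\kappa_j}\le e^{-g_{ij}}\le\frac{|\kappa_i-\kappa_j|}{\kappa_i+\kappa_j}.
\end{equation}
If the signs are opposite, the same formula holds with $\cosh$ in place of $\sinh$. From the two formulas we see that
\begin{equation}\label{far}
g_{ij}\le C\kappa_i/\kappa_j\quad\text{if }\kappa_i\le\kappa_j/2,\text{ or if }\kappa_i\le\kappa_j\text{ and }x_ix_j<0 .
\end{equation}
For $l\in\Z$ let
$$
\Lambda_l^\pm=\{j:\ \pm x_j>2,\ 2^{-l-2}<\kappa_j\le2^{-l}\},\qquad N_l=\#\Lambda_l^++\#\Lambda_l^- .
$$
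Every index belongs to two of these blocks. The blocks are empty for $l$ below some $l_0$, and sums over $l$ in this section start at $l_0$.

\begin{lem}\label{dyadic}
Condition {\rm(d)} is equivalent to
\begin{equation}\label{dprime}
\sum_l4^{-l}\sum_\pm\ \sum_{i\ne j\in\Lambda_l^\pm}(1+g_{ij})<\infty .
\end{equation}
It implies that
\begin{equation}\label{count}
\sum_l4^{-l}N_l^2<\infty,\qquad \sum_j\kappa_j^2\;\#\{i:\kappa_i\ge\kappa_j/2\}<\infty .
\end{equation}
\end{lem}
\begin{proof}
Inside a block, \eqref{green} gives $g_{ij}\ge\log(5/3)$, so (d) implies \eqref{dprime}. Clearly \eqref{dprime} implies the first statement in \eqref{count}. The second series there is at most
$$
\sum_{l'\le l}4^{-l}N_lN_{l'}=\sum_{l'\le l}2^{l'-l}(2^{-l}N_l)(2^{-l'}N_{l'})\le2\sum_l4^{-l}N_l^2 .
$$
Now assume \eqref{dprime}. A pair $i\ne j$ with $\kappa_i\le\kappa_j$ either lies in a common block or satisfies \eqref{far}. The pairs of the first kind are controlled by \eqref{dprime}. For those of the second kind $\kappa_i\kappa_jg_{ij}\le C\kappa_i^2$, and they are controlled by \eqref{count}.
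\end{proof}

The next proof uses Hardy's inequalities with the weight $m$ \cite{hlp}. For nonnegative sequences they read
\begin{equation}\label{hardy}
\begin{split}
\sum_{m\ge1}m\bigg(\sum_{k\ge m}\frac{u_k}k\bigg)^2&\le C\sum_{m\ge1}mu_m^2,\\
\sum_{m\ge1}m\bigg(\frac1m\sum_{k\le m}u_k\bigg)^4&\le C\sum_{m\ge1}mu_m^4 .
\end{split}
\end{equation}

\begin{thm}\label{necmass}
If \eqref{main} holds, then $\rho$ satisfies conditions {\rm(c)} and {\rm(d)} of Definition~\ref{class}.
\end{thm}
\begin{proof}
We treat the blocks $\Lambda_l^+$; the others are handled by replacing $x$ with $-x$. Let $\kappa=2^{-l}$ and $r=4(\cosh\kappa-1)$, so that $r\le C\kappa^2$. We first bound the polynomials on the complex disk $|x-2|\le r$.

With $a_0=1$, set
$$
V_k=|b_{k-1}|+|a_{k-1}-1|+|a_k-1|,\qquad w_m^2=\sum_{k\ge m}\frac{V_k}k,\qquad W_m=\sqrt{\kappa^2+w_m^2}.
$$
The sequences $w_m$ and $W_m$ are nonincreasing, and $\sum mw_m^4<\infty$ by \eqref{hardy}. If $q_m=a_m(p_m-p_{m-1})$, then \eqref{rec} becomes
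$$
q_{m+1}=q_m+(x-b_m-a_m-a_{m+1})p_m,\qquad p_{m+1}=p_m+q_{m+1}/a_{m+1}.
$$
Hence $Y_m=W_{m+1}|p_m|+|q_m|$ satisfies, for $|x-2|\le r$,
$$
Y_m\le(1+CW_m)\Big(1+\frac{r+V_m}{W_m}\Big)Y_{m-1}.
$$
Since $V_m=m(W_m^2-W_{m+1}^2)$, summation by parts gives
$$
\sum_{m=1}^n\frac{V_m}{W_m}\le2\sum_{m=1}^nm(W_m-W_{m+1})\le2\sum_{m=1}^nW_m .
$$
It follows that $\log|p_n|\le C\sum_{m\le n}W_m+\log(C/\kappa)$ on the disk. Therefore the numbers
$$
\omega_n=(n+1)^2\max\Big\{1,\ \max_{|x-2|\le r}|p_n(x)|^2\Big\}
$$
satisfy
\begin{equation}\label{omega}
\log\omega_n\le C\big(\kappa(n+1)+B_\kappa\big),\qquad B_\kappa=1+|\log\kappa|+\sum_{m:\,w_m>\kappa}w_m .
\end{equation}
Summing over the dyadic values of $\kappa$, and then using H\"older's inequality and \eqref{hardy}, we get
\begin{equation}\label{sumB}
\sum_\kappa\kappa^2B_\kappa^2\le C+C\sum_{k\le m}w_kw_m^3\le C+C\sum_mmw_m^4<\infty .
\end{equation}

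Now fix a nonempty block $\Lambda=\Lambda_l^+$ and consider the matrix
$$
G=\bigg[\sum_{m\ge0}\frac{\phi_i(m)\phi_j(m)}{\omega_m}\bigg]_{i,j\in\Lambda}.
$$
It represents the compression of $\omega^{-1}$ to the span of the orthonormal vectors $\phi_j$, $j\in\Lambda$. Applying Jensen's inequality to each vector of an orthonormal eigenbasis of this compression, we find
\begin{equation}\label{lowdet}
\log\det G\ge-\sum_{j\in\Lambda}\sum_m\phi_j(m)^2\log\omega_m\ge-C\sum_{j\in\Lambda}(\kappa X_j+B_\kappa).
\end{equation}

For an upper bound, let $\zeta_j=(x_j-2)/r\in(0,1/2]$. If a real polynomial $f$ satisfies $|f|\le1$ on the unit disk, then the Cauchy-Schwarz inequality for its coefficients gives the matrix inequality $[f(\zeta_i)f(\zeta_j)]\le[(1-\zeta_i\zeta_j)^{-1}]$. We apply this to $f(\zeta)=(m+1)\omega_m^{-1/2}p_m(2+r\zeta)$ and sum over $m$. This gives $G\le2[\sqrt{\rho_i\rho_j}\,(1-\zeta_i\zeta_j)^{-1}]$. By Cauchy's determinant formula,
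$$
\det G\le\prod_{j\in\Lambda}\frac{2\rho_j}{1-\zeta_j^2}\ \prod_{i\ne j\in\Lambda}\left|\frac{\zeta_i-\zeta_j}{1-\zeta_i\zeta_j}\right| .
$$
Each factor in the last product is at most $1/2$, and by \eqref{green} it is also at most $Ce^{-g_{ij}}$. Comparing with \eqref{lowdet} we obtain
$$
\sum_{j\in\Lambda}\log\frac1{\rho_j}+c\sum_{i\ne j\in\Lambda}(1+g_{ij})\le C\kappa\sum_{j\in\Lambda}X_j+CNB_\kappa,\qquad N=\#\Lambda .
$$
Since $B_\kappa\ge1$, the last term is at most $\frac c2N(N-1)+C'B_\kappa^2$, and the first part of this is absorbed by the left-hand side. Multiply by $\kappa^2$ and sum over the blocks. The right-hand side is then finite by \eqref{ims2} and \eqref{sumB}. This proves (c) and \eqref{dprime}.
\end{proof}

In the other direction, conditions (c) and (d) force the eigenvectors to stay near the origin, whatever the density may be.

\begin{lem}\label{position}
If $\rho\in\cN$ then $\sum_j\kappa_j^3X_j<\infty$.
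\end{lem}
\begin{proof}
Fix $j$ and suppose that $x_j>2$, the other case being symmetric. Let $S$ be the finite set of indices $i\ne j$ with $\kappa_i\ge\kappa_j/2$. Let $S'$ be the subset on which $x_i>2$ and $\kappa_i\le2\kappa_j$, and put
$$
\Gamma_j=1+\#S+\sum_{i\in S'}g_{ij}.
$$
By (d) and \eqref{count}, $\sum_j\kappa_j^2\Gamma_j<\infty$.

For $i\in S$ let $d_i$ be the least odd integer with $d_i\kappa_i\ge1$, and set
$$
R_i(x)=1-\frac{T_{d_i}(x/2)}{T_{d_i}(x_i/2)} .
$$
With $t=2\cosh(\kappa_j/2)$ we have $|R_i|\le2$ on $[-t,t]$. If $x_i<-2$ then $R_i(x_j)\ge1$. If $x_i>2$ then, since $1\le d_i\kappa_i\le C$,
$$
|R_i(x_j)|=\frac{|\cosh d_i\kappa_i-\cosh d_i\kappa_j|}{\cosh d_i\kappa_i}\ge c\,\frac{|\kappa_i-\kappa_j|}{\kappa_i}.
$$
Thus $|R_i(x_j)|\ge ce^{-g_{ij}}$ for $i\in S'$, and $|R_i(x_j)|\ge c$ for the other $i\in S$. Consider
$$
q(x)=\frac{T_m(x/t)}{T_m(x_j/t)}\prod_{i\in S}\frac{R_i(x)}{R_i(x_j)} .
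$$
This polynomial has degree at most $m+C\Gamma_j/\kappa_j$. It equals $1$ at $x_j$ and vanishes at $x_i$ for $i\in S$. The rest of the support of $\rho$ lies in $[-t,t]$. There $|q|\le\exp(C\Gamma_j-m\kappa_j/2)$, because $x_j/t\ge\cosh(\kappa_j/2)$.

The number $\pi_j(n)$ is the squared distance in $L^2(\rho)$ from $\rho_j^{-1/2}\chi_{\{x_j\}}$ to the polynomials of degree less than $n$. Using $\rho_j^{-1/2}q$ as an approximation, we find
$$
\pi_j(n)\le\min\left\{1,\ \rho_j^{-1}\exp(C\Gamma_j-n\kappa_j)\right\}
$$
for all $n$, provided that $C$ is large enough. Summing over $n$ gives $\kappa_jX_j\le C(\Gamma_j+\log(1/\rho_j))$, and the lemma follows from (c).
\end{proof}

\section{Test polynomials}\label{se5}
It remains to construct polynomials on which $\cD$ is small. We begin by cutting $\log v$ into dyadic pieces. Put $\tau=|\sin\theta|$. Fix a smooth function $0\le\zeta\le1$ which equals $1$ on $[1/2,4]$ and is supported in $[1/4,8]$. For $l\ge1$ define the even function
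$$
f_l(\theta)=\zeta(2^l\tau)\log v(2\cos\theta).
$$
Then $v=e^{f_l}$ on the set $I_l=\{2^{-l-1}\le\tau\le2^{2-l}\}$.

\begin{lem}\label{pieces}
If {\rm(b)} holds, then the numbers $\gamma_l\ge0$ defined by
$$
\gamma_l^2=4^{-l}\|f_l\|^2+2^{-l}\int f_l^2\,d\theta
$$
satisfy $\sum_l\gamma_l^2<\infty$.
\end{lem}
\begin{proof}
By (b), the odd function $g=\sin\theta\log v(2\cos\theta)$ has $\|g\|<\infty$. For $\theta,\theta'\in(0,\pi)$ we have
$$
2g(\theta)=(g(\theta)-g(\theta'))+(g(\theta)-g(-\theta')),\qquad |e^{i\theta}-e^{i\theta'}|\le|e^{i\theta}-e^{-i\theta'}| .
$$
Since $\int_0^\pi|e^{i\theta}-e^{-i\theta'}|^{-2}d\theta'=1/\sin\theta$, formula \eqref{douglas} gives
\begin{equation}\label{hardy2}
\int\frac{g^2}\tau\,d\theta\le C\|g\|^2 .
\end{equation}
This bounds $\sum_l2^{-l}\int f_l^2\,d\theta$.

Next, $2^{-l}f_l=\eta_lg$, where $\eta_l=Z(2^l\sin\theta)$ and $Z(t)=\zeta(|t|)/t$. The function $Z$ is smooth and supported in $1/4\le|t|\le8$. Hence $\sum_l\eta_l^2\le C$ and
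$$
\sum_l|\eta_l(\theta)-\eta_l(\theta')|^2\le C\min\left\{1,\ |e^{i\theta}-e^{i\theta'}|^2/\tau(\theta)^2\right\}.
$$
Inserting these bounds in \eqref{douglas} we get $\sum_l\|\eta_lg\|^2\le C\|g\|^2+C\int g^2\tau^{-1}d\theta$, and \eqref{hardy2} completes the proof.
\end{proof}

The cutoffs in the next proof are fast decreasing polynomials in the sense of \cite{it}. The ones we need can be written down explicitly.

\begin{lem}\label{test}
If $\rho\in\cN$, then for all large $n$ there are polynomials $\Pi_n\ge0$ on $\R$, of degree at most $Cn$, such that $\sum_n\cD(\Pi_n)<\infty$.
\end{lem}
\begin{proof}
We divide the construction into five steps.

\emph{Step 1. The scale.} For $l\ge1$ set
$$
\epsilon_l=2^{-l/2}+\sum_{i\ge1}2^{-|l-i|/2}(\gamma_i+2^{-i}N_i).
$$
By Lemmas~\ref{dyadic} and \ref{pieces}, $\sum\epsilon_l^2<\infty$. Moreover
\begin{equation}\label{env}
\begin{gathered}
\epsilon_l\le2^{|l-i|/2}\epsilon_i,\qquad \#\{j:\kappa_j>2^{-l}\}\le C2^l\epsilon_l,\\
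\|f_l\|_{L^2}\le2^{l/2}\epsilon_l,\qquad \|f_l\|_{L^1}\le C\epsilon_l .
\end{gathered}
\end{equation}
The sequence $4^l\epsilon_l$ grows by a factor between $2^{3/2}$ and $2^{5/2}$ at each step. For large $n$ let $L$ be the largest index with $4^L\epsilon_L\le n$, and set
$$
\lambda=\lambda_n=2^{-L},\qquad \eta=e^{-n\lambda}.
$$
Then $\lambda_n\to0$ and
\begin{equation}\label{scale}
\epsilon_L\le n\lambda^2,\qquad n\lambda\ge n^{1/3},\qquad \sum_nn\lambda_n^4\le C\sum_l\epsilon_l^2<\infty .
\end{equation}
The second inequality comes from $\epsilon_L\ge2^{-L/2}$. The third holds because a given value of $L$ occurs only for $n<4^{L+1}\epsilon_{L+1}$. In particular, $L\eta$ and $\eta^{1/2}$ are at most $n\lambda^4$ for large $n$.

\emph{Step 2. One polynomial for each scale.} For $1\le l\le L$ let $\varphi_{l,n}$ be the orthonormal polynomial of degree $n$ for $e^{f_l}d\theta/2\pi$. Its coefficients are real, so $Q_l=|\varphi_{l,n}(e^{i\theta})|^2$ is a polynomial of degree $n$ in $x=2\cos\theta$. Put
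$$
\delta_{l,n}=\int\Psi(Q_le^{f_l})\,\frac{d\theta}{2\pi}.
$$
By \eqref{SS} and Lemma~\ref{pieces},
\begin{equation}\label{sumdelta}
\sum_n\sum_{l\le L}4^{-l}\delta_{l,n}\le\sum_l4^{-l}\|f_l\|^2<\infty .
\end{equation}
Let $\cP_z$ be the Poisson probability measure on the circle at the point $z$. For $|z|=e^{-\lambda}$, subharmonicity and Jensen's inequality give
\begin{align*}
\log|\varphi_{l,n}(z)|^2&\le\log\int Q_le^{f_l}\,d\cP_z+\int|f_l|\,d\cP_z\\
&\le\log\frac C\lambda+C\lambda^{-1/2}\|f_l\|_{L^2}.
\end{align*}
By \eqref{env}, $\|f_l\|_{L^2}\le\lambda^{-1/2}\epsilon_L$. So by \eqref{scale} the right-hand side is at most $Cn\lambda$. The maximum of $|\varphi_{l,n}|$ on the unit circle is at most $e^{n\lambda}$ times its maximum on $|z|=e^{-\lambda}$. Hence there is a constant $C_0>0$ with
\begin{equation}\label{supQ}
0\le Q_l\le e^{C_0n\lambda}\quad\text{on }[-2,2],\qquad 1\le l\le L .
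\end{equation}

\emph{Step 3. Joining the scales.} Let $M$ be the least integer with $(3/4)^M\le e^{-(C_0+2)n\lambda}$, and set
$$
t_l=\left(\frac{\sin2^l\theta}{2^l\sin\theta}\right)^2,\qquad
s_l=\sum_{k=0}^M\binom{2M+1}kt_l^k(1-t_l)^{2M+1-k}.
$$
These are polynomials in $x$ with values in $[0,1]$ on $[-2,2]$. If $\tau\le2^{-l-1}$ then $t_l\ge3/4$, and so $s_l\le(4t_l(1-t_l))^M\le(3/4)^M$. If $\tau\ge2^{1-l}$ then $t_l\le1/4$, and in the same way $1-s_l\le(3/4)^M$. Define
$$
\chi_l=s_l\prod_{1\le i<l}(1-s_i),\qquad \chi_*=\prod_{i=1}^L(1-s_i),\qquad Q=\sum_{l=1}^L\chi_lQ_l .
$$
On $[-2,2]$ the functions $\chi_1,\dots,\chi_L,\chi_*$ are nonnegative and add up to $1$. We have $\chi_l\le(3/4)^M$ outside $I_l$, and $\chi_*\le(3/4)^M$ for $\tau\ge2\lambda$. The degree of $Q$ is at most $C2^LM+n\le Cn$.

By the convexity of $\Psi$,
$$
\Psi((Q+\eta)v)\le\sum_{l=1}^L\chi_l\,\Psi((Q_l+\eta)v)+\chi_*\Psi(\eta v).
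$$
We integrate this against $\mu$. On $I_l$ we have $v=e^{f_l}$ and $d\mu\le C4^{-l}d\theta$. By \eqref{psi}, the $l$th term therefore contributes at most $C4^{-l}\delta_{l,n}+\eta$ there. Outside $I_l$ we use
$$
\Psi((Q_l+\eta)v)\le2e^{C_0n\lambda}v+n\lambda+|\log v|
$$
and the bound on $\chi_l$, and the contribution is at most $C\eta$. Likewise, the last term contributes at most $C\eta$ on $\{\tau\ge2\lambda\}$. On $\{\tau\le2\lambda\}$ it contributes at most
$$
\int_{\tau\le2\lambda}(\eta v+n\lambda+|\log v|)\,d\mu\le\eta+Cn\lambda^4+C\sum_{l\ge L}4^{-l}\epsilon_l\le Cn\lambda^4,
$$
by \eqref{env} and \eqref{scale}. Altogether
\begin{equation}\label{glue}
\int\Psi((Q+\eta)v)\,d\mu\le C\sum_{l\le L}4^{-l}\delta_{l,n}+Cn\lambda^4 .
\end{equation}

\emph{Step 4. Positivity.} By \eqref{supQ} we have $0\le Q\le e^{C_0n\lambda}$ on $[-2,2]$. For $\tau\le\lambda/2$ all the $\chi_l$ are small, and $Q\le L\eta^2\le\eta$. Let $x=z+1/z$ with $z=\pm e^{-\kappa}$. The function $z^{\deg Q}Q(z+1/z)$ is a polynomial in $z$, and $\cP_z(\{\tau>\lambda/2\})\le C\kappa/\lambda$. Subharmonicity therefore gives
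$$
\log|Q(x)|\le\kappa\deg Q-n\lambda+(C_0+1)n\lambda\cdot C\kappa/\lambda .
$$
Thus $|Q(x)|\le\eta e^{C_1n\kappa}$ for all $\kappa\ge0$, with some positive integer $C_1$ independent of $n$. Set
$$
\tilde Q=Q+\eta+4\eta\,T_{C_1n}(x/2)^2,\qquad \lambda_*=\frac\lambda{4C_1}.
$$
Since $4T_{C_1n}(x/2)^2\ge e^{2C_1n\kappa}$, we have $\tilde Q\ge0$ on $\R$. Moreover
\begin{equation}\label{Qt}
\begin{aligned}
&Q+\eta\le\tilde Q\le Q+5\eta&&\text{on }[-2,2],\\
&\tilde Q(\pm2\cosh\kappa)\le6\eta^{1/2}&&\text{for }0\le\kappa\le\lambda_* .
\end{aligned}
\end{equation}

\emph{Step 5. Removing the masses.} By \eqref{env} and \eqref{scale}, the number of indices with $\kappa_j>\lambda_*$ is at most $C\epsilon_L/\lambda\le Cn\lambda$. Let $d=\lceil1/\lambda_*\rceil$ and
$$
R=\prod_{\kappa_j>\lambda_*}R_j,\qquad R_j(x)=1-\left(\frac{U_{d-1}(x/2)}{U_{d-1}(x_j/2)}\right)^4 .
$$
Then $\deg R\le Cn$, the polynomial $R$ vanishes at these $x_j$, and $0\le R\le1$ for $|x|\le2\cosh\lambda_*$. Since $d\ge2$ and $d\kappa_j\ge1$,
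$$
|U_{d-1}(x_j/2)|=\frac{\sinh d\kappa_j}{\sinh\kappa_j}\ge d\cosh\frac{d\kappa_j}2\ge d\cosh\frac12 .
$$
Hence $1-R_j\le\cosh^{-4}(1/2)<1$ on $[-2,2]$. Also $\int U_{d-1}(x/2)^4\,d\mu=d$, because $U_{d-1}^2=\sum_{k<d}U_{2k}$. It follows that $-\int\log R_j\,d\mu\le Cd^{-3}\le C\lambda^3$, and so
\begin{equation}\label{logR}
-\int\log R\,d\mu\le Cn\lambda^4 .
\end{equation}

We take $\Pi_n=\tilde QR^2$. It is nonnegative on $\R$ and has degree at most $Cn$. By (a), the measure $\rho_s$ is carried by $\pm2$ and the points $x_j$, so \eqref{Qt} gives $\int\Pi_n\,d\rho_s\le6\eta^{1/2}$. On $[-2,2]$, \eqref{psi} and \eqref{Qt} give
$$
\Psi(\Pi_nv)\le\Psi((Q+\eta)v)+4\eta v-2\log R .
$$
From \eqref{glue} and \eqref{logR} we conclude that
$$
\cD(\Pi_n)\le C\sum_{l\le L}4^{-l}\delta_{l,n}+Cn\lambda_n^4,
$$
which is summable by \eqref{scale} and \eqref{sumdelta}.
\end{proof}

We can now prove the main result.

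\begin{thm}\label{thmain}
Let $\rho$ be a probability measure on $\R$ with compact infinite support and recurrence coefficients $(a,b)$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $\sum_{n\ge1}n\left((a_n-1)^2+b_n^2\right)<\infty$;
\item[(ii)] $\rho\in\cN$, that is, $\rho$ satisfies conditions {\rm(a)--(d)} of Definition~\ref{class}.
\end{itemize}
\end{thm}
\begin{proof}
Theorems~\ref{necac} and \ref{necmass} show that (i) implies (ii).

Conversely, let $\rho\in\cN$. Then $\log v\in L^1(\mu)$, and $\sum\kappa_j^2<\infty$ by \eqref{count}. So $\cE_0<\infty$ by \eqref{KS}, and the results of Section~\ref{se2} apply. Lemma~\ref{position} and \eqref{ims2} give $\sum\Delta_n<\infty$. By Lemmas~\ref{var} and \ref{test}, there is an integer $K$ such that
$$
\cE_{Kn}\le\cD(\Pi_n)+\Delta_{Kn}
$$
for large $n$, and the right-hand side is summable. Since $\cE_n$ is nonincreasing, $\cW=\sum\cE_n<\infty$.
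\end{proof}

For exponential decay, multiplication by a Bernstein-Szeg\H{o} weight preserves the rate, but the masses have to take their canonical values \cite{ds,gi}. For the rate \eqref{main} there is no such link between the masses and the density, and many more multipliers are allowed.

\begin{coro}
Suppose that $\rho$ satisfies \eqref{main}. Then so does the probability measure obtained, after normalization, by any of the following operations:
\begin{itemize}
\item[(i)] multiplying $\sigma$ by $e^f$, where $f\in L^1(\mu)$ is real, $\sum k\,c_k(f)^2<\infty$ and $e^f\sigma$ is integrable;
\item[(ii)] removing any set of mass points;
\item[(iii)] replacing the masses $\rho_j$ by summable positive masses $\rho_j'$ for which $\sum\kappa_j^2|\log\rho_j'|<\infty$.
\end{itemize}
\end{coro}
\begin{proof}
Each operation preserves (a)--(d). So does multiplication by a constant, since $\sum\kappa_j^2<\infty$.
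\end{proof}

\begin{coro}\label{eig}
Let $\{x_j\}$ be a bounded set of distinct points in $\R\setminus[-2,2]$ with no accumulation points other than $\pm2$. It is the spectrum outside $[-2,2]$ of a Jacobi matrix satisfying \eqref{main} if and only if {\rm(d)} holds.
\end{coro}
\begin{proof}
The necessity is contained in Theorem~\ref{thmain}. If (d) holds, then \eqref{count} and the Cauchy-Schwarz inequality give $\sum\kappa_j^2(1+|\log\kappa_j|)<\infty$. Hence a multiple of $\mu+\sum\kappa_j^2\delta_{x_j}$ belongs to $\cN$.
\end{proof}

\begin{example}
Let $x_j=2\cosh\kappa_j$ with $\kappa_j=1/(j\log^sj)$, where $j\ge2$ and $s>0$. Then $N_l$ is comparable to $2^ll^{-s}$, and the gaps between the $\kappa_j$ in a block are comparable to $2^{-l}/N_l$. The inner sum in \eqref{dprime} is therefore comparable to $N_l^2$, and (d) holds exactly when $s>1/2$. For $1/2<s\le1$ we obtain matrices satisfying \eqref{main} for which $\sum\kappa_j=\infty$. By \cite{hs} they are not trace class perturbations of the Chebyshev matrix.

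On the other hand, let the $\kappa_j$ be the numbers $2^{-m}$ and $2^{-m}+\exp(-4^m)$, $m\ge1$. They tend to zero geometrically, but each close pair contributes at least a fixed amount to the series in (d). So no Jacobi matrix with these eigenvalues satisfies \eqref{main}.
\end{example}

\begin{thebibliography}{99}

\bibitem{ba} G. Baxter, \emph{A convergence equivalence related to polynomials orthogonal on the unit circle}, Trans. Amer. Math. Soc. \textbf{99} (1961), 471--487.

\bibitem{cfks} H. L. Cycon, R. G. Froese, W. Kirsch and B. Simon, \emph{Schr\"odinger operators with application to quantum mechanics and global geometry}, Springer, Berlin, 1987.

\bibitem{ds} D. Damanik and B. Simon, \emph{Jost functions and Jost solutions for Jacobi matrices, II. Decay and analyticity}, Int. Math. Res. Not. (2006), Art. ID 19396.

\bibitem{ger} J. S. Geronimo, \emph{Scattering theory, orthogonal polynomials, and $q$-series}, SIAM J. Math. Anal. \textbf{25} (1994), 392--419.

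\bibitem{gi} J. S. Geronimo and P. Iliev, \emph{Bernstein-Szeg\H{o} measures, Banach algebras, and scattering theory}, Trans. Amer. Math. Soc. \textbf{369} (2017), 5581--5600.

\bibitem{gn} J. S. Geronimo and P. G. Nevai, \emph{Necessary and sufficient conditions relating the coefficients in the recurrence formula to the spectral function for orthogonal polynomials}, SIAM J. Math. Anal. \textbf{14} (1983), 622--637.

\bibitem{gib} B. L. Golinskii and I. A. Ibragimov, \emph{On Szeg\H{o}'s limit theorem}, Math. USSR-Izv. \textbf{5} (1971), 421--444.

\bibitem{gky} L. Golinskii, A. Kheifets and P. Yuditskii, \emph{The scattering problem in Ryckman's class of Jacobi matrices}, arXiv:1002.2790.

\bibitem{gus} G. Sh. Guseinov, \emph{The determination of an infinite Jacobi matrix from the scattering data}, Soviet Math. Dokl. \textbf{17} (1976), 596--600.

\bibitem{hlp} G. H. Hardy, J. E. Littlewood and G. P\'olya, \emph{Inequalities}, 2nd ed., Cambridge University Press, 1952.

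\bibitem{hs} D. Hundertmark and B. Simon, \emph{Lieb-Thirring inequalities for Jacobi matrices}, J. Approx. Theory \textbf{118} (2002), 106--130.

\bibitem{ib} I. A. Ibragimov, \emph{A theorem of Gabor Szeg\H{o}}, Mat. Zametki \textbf{3} (1968), 693--702.

\bibitem{it} K. G. Ivanov and V. Totik, \emph{Fast decreasing polynomials}, Constr. Approx. \textbf{6} (1990), 1--20.

\bibitem{ks} R. Killip and B. Simon, \emph{Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. (2) \textbf{158} (2003), 253--321.

\bibitem{ry1} E. Ryckman, \emph{A strong Szeg\H{o} theorem for Jacobi matrices}, Comm. Math. Phys. \textbf{271} (2007), 791--820; erratum, \textbf{275} (2007), 581--585.

\bibitem{ry2} E. Ryckman, \emph{A spectral equivalence for Jacobi matrices}, J. Approx. Theory \textbf{146} (2007), 252--266.

\bibitem{simon} B. Simon, \emph{Orthogonal polynomials on the unit circle, Part 1}, Amer. Math. Soc. Colloq. Publ. 54, Providence, RI, 2005.

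\bibitem{simon2} B. Simon, \emph{Szeg\H{o}'s theorem and its descendants}, Princeton University Press, Princeton, NJ, 2011.

\end{thebibliography}

\end{document}
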